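\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}
\def\D{\mathcal{D}}\def\h{\mathcal{H}}\def\Fu{\mathcal{G}}
\def\hT{\mathcal{T}}\def\hF{\mathcal{F}}\def\hP{\mathcal{P}}
\def\hU{\mathcal{U}}\def\hV{\mathcal{V}}\def\hI{\mathcal{I}}
\def\hC{\mathcal{C}}\def\hZ{\mathcal{Z}}
\def\wD{\widehat{\mathcal{D}}}\def\wh{\widehat{\mathcal{H}}}
\def\hreg{\mathfrak{h}^{\mathrm{reg}}_\Delta}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Br}{Br}
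\DeclareMathOperator{\add}{add}\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\im}{Im}

\title[Fusion-stable stability conditions]{Fusion-stable stability conditions in all Coxeter types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parindent{0em}
\setlength{\parskip}{5pt}

\begin{abstract}
Let $\mathcal{G}$ be a fusion category acting on the 2-Calabi-Yau category of a finite graph, so that the graph folds onto a connected Coxeter graph of any type. We prove that the entire space of $\mathcal{G}$-stable stability conditions is connected and contractible, and that it is the universal cover of the associated hyperplane complement. This extends a theorem of Qiu and Zhang from one component in finite type to the whole space in every type. It contains the faithfulness and contractibility conjectures of Heng and Licata.

We also classify finite hearts and spherical objects. One application is that the stability space of the minimal resolution of every Kleinian singularity is contractible.
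\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The 2-Calabi-Yau category $\D_2(\Omega)$ of a graph $\Omega$ carries a braid group action by spherical twists. Its space of stability conditions is expected to be a topological model for this action. For ADE graphs, Bridgeland \cite{B2} found a component that covers the complement of the root hyperplanes. This component is simply connected \cite{BT} and contractible \cite{QW}.

Fusion actions bring in the other Coxeter graphs. Qiu and Zhang \cite[Thm.~5.5]{QZ} realized the universal cover of the hyperplane complement of any finite Coxeter group as a component of a fusion-stable stability space. Heng and Licata \cite{HL}, extending Ikeda \cite{I}, constructed a covering by a distinguished component for every Coxeter graph. They conjectured that the braid action is faithful and that this component is contractible \cite[Conj.~7.10, 7.12]{HL}.

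The $K(\pi,1)$-conjecture for Artin groups was recently proved in \cite{O1}. The companion paper \cite{O2} computes the stabilizers of framing objects in a variant of the Heng-Licata category with different fusion labels. For that variant, the two conjectures are a short step from \cite{O1,O2}.

These results concern one component, or the braid orbit of a standard object. They do not exclude other components or other spherical objects, and stability spaces can be disconnected \cite{N}. For $\D_2(\Omega)$, connectedness and the classification of spherical objects are known in Dynkin type \cite{BDL,HW} and in affine type $A$ \cite{IU,IUU}. We know of no earlier proof in affine types $D$ and $E$, or for wild graphs. We settle all cases.

\begin{itemize}
\item[\textbf{Setup}] Let $\Omega$ be a finite graph without loops, possibly with multiple edges. Let a fusion category $\Fu$ act on $\D=\D_2(\Omega)$, preserving the canonical heart $\h$ and folding $\Omega$ onto a connected Coxeter graph $\Delta$ (Definition~\ref{def:fold}). The action may be trivial. Stability conditions satisfy the support property.
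\end{itemize}
\begin{description}
\item[Corollary \ref{cor:class}] Up to shift, every $\Fu$-stable finite heart is in the $\Br_\Delta$-orbit of $\h$. Every spherical object is in the $\Br_\Omega$-orbit of a simple object.
\item[Theorem \ref{thm:gap}] If $\Omega$ is connected, every stability condition on $\D$ has a finite heart after a rotation.
\item[Theorem \ref{thm:main}] The whole space $\Stab(\D)^\Fu$ is contractible, and $\Br_\Delta$ acts freely on it. It is the universal cover of the hyperplane complement $\Upsilon_\Delta$.
\end{description}

Several tools are adapted from earlier work.
\begin{itemize}
\item Harmonic heights come from \cite{O1,O2}. Lemma~\ref{lem:ineq}, Proposition~\ref{prop:split} and Lemma~\ref{lem:two} are modelled on the convex subobject estimate, the isolated layer obstruction and the two-point comparison of \cite{O1}. Section~\ref{sec:faith} follows the filtration scheme of that paper. We prove all the versions that we use.
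\item Reducing the amplitude of a complex by tilting in finite type is the method of \cite{HW}. Lemma~\ref{lem:survive} is a form of the spectral sequence argument of \cite{IU}.
\end{itemize}
The new steps are a descent for complexes that are not known in advance to lie in a braid orbit (Section~\ref{sec:hearts}), and the analysis of an arbitrary stability condition (Section~\ref{sec:gap}).

\section{Preliminaries}

\subsection{Basics}\

\textbf{2-Calabi-Yau categories.}
We work over an algebraically closed field $\mathbf{k}$ of characteristic zero. Write $\Hom^n(E,F)=\Hom(E,F[n])$ and $\hom^n=\dim\Hom^n$. Two objects are \emph{orthogonal} if all these spaces vanish. A heart is \emph{finite} if it has finite length and finitely many simples.

Let $\D=\D_2(\Omega)$ be the finite-dimensional derived category of the completed 2-Calabi-Yau Ginzburg algebra of $\Omega$. We use only the following standard properties (cf.\ \cite{ST,B2,QZ}). They also hold in the zigzag model of \cite{HL}.
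\begin{itemize}
\item $\D$ is Hom-finite and $\hom^n(E,F)=\hom^{2-n}(F,E)$.
\item $\D$ has a finite heart $\h$ whose simples $S_v$, $v\in\Omega_0$, are spherical. The number of edges between $v$ and $v'$ is $\hom^1(S_v,S_{v'})$.
\item The spherical twists $\Phi_v$ give an action of $\Br_\Omega$ up to isomorphism. The hearts $\Phi_v\h$ and $\Phi_v^{-1}\h$ are the backward and forward tilts of $\h$ at $S_v$, and $\Phi_vS_v=S_v[-1]$.
\item The category of a full subgraph is the thick subcategory generated by its simples.
\end{itemize}
The Grothendieck group $K$ has basis $\alpha_v=[S_v]$. The Euler form $(-,-)$ is the Cartan form, and $\Phi_v$ acts as a simple reflection. For $M,N\in\h$ we have
\begin{equation}\label{eq:euler}
(M,N)=\hom(M,N)+\hom(N,M)-\hom^1(M,N).
\end{equation}
Inequalities between vectors are coordinatewise. A vector $x\in K_\RR$ is \emph{sincere} if all its coordinates are positive. It is \emph{antidominant} if $(x,\alpha_v)\le0$ for all $v$; then $wx\ge x$ for all $w$ in the Weyl group $W_\Omega$.

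The cohomology objects $H^lE\in\h$ are the \emph{layers} of $E$. We use the usual notation $\D^{\le l}$, $\D^{\ge l}$, $\D^{[a,b]}$ and $\tau_{\le l}$.

\textbf{Framing.}
Attach a new leaf to each vertex $v$ of $\Omega$. Let $\wD\supset\D$ be the category of the enlarged graph, with heart $\wh$, and let $O_v$ be the simple at the leaf attached to $v$. For $M\in\h$, the space $\Hom^*(O_v,M)$ is concentrated in degree one. Hence
\begin{equation}\label{eq:frame}
\hom^{l+1}(O_v,E)=[H^lE:S_v]\qquad(E\in\D).
\end{equation}

\begin{lemma}\label{lem:survive}
Let $X\in\wD^{\ge0}$, $N=H^0X$, $Y\in\wD$ and $l\in\ZZ$.
\begin{enumerate}
\item $\hom^1(H^lY,N)\le\hom^{1-l}(Y,X)$.
\item If $\tau_{>l}Y$ is orthogonal to $N$, then $\hom(H^lY,N)\le\hom^{-l}(Y,X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $n\in\{0,1\}$, the natural maps
\[
\Hom^n(H^lY,N)\to\Hom^{n-l}(\tau_{\le l}Y,N)\to\Hom^{n-l}(\tau_{\le l}Y,X)
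\]
are injective for degree reasons. The obstruction to extending an element of the middle group to $Y$ lies in $\Hom^{n-l+1}(\tau_{>l}Y,N)$. In (2) this vanishes by hypothesis. In (1) it vanishes because $\Hom^{\ge3}$ is zero on $\wh$. Now compose the extension with $N\to X$.
\end{proof}

\subsection{Weighted foldings}\

Let $\Fu$ act on $\D$ by exact functors $\Psi_\gamma$. The functor of the dual object is both left and right adjoint to $\Psi_\gamma$. Sums over $\gamma$ run over the simples of $\Fu$. Put
\[
r_\gamma=\frac{\FP(\gamma)}{\sum_{\gamma'}\FP(\gamma')^2},\qquad R=\sum_\gamma r_\gamma[\gamma].
\]
Then $[\gamma]R=R[\gamma]=\FP(\gamma)R$ and $R^2=R$ \cite[\S3.3]{EGNO}. We let $R$ act on $K_\RR$.

A class of objects is \emph{$\Fu$-stable} if all $\Psi_\gamma$ preserve it. An object $X$ is \emph{saturated} if $\add X$ is $\Fu$-stable.

\begin{lemma}\label{lem:sat}
The sum $X$ of the simples of a $\Fu$-stable finite heart is saturated.
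\end{lemma}
\begin{proof}
For $M$ in the heart put $f(M)=\sum r_\gamma\hom(\Psi_\gamma X,M)$. Adjunction gives $f(\Psi_\gamma M)=\FP(\gamma)f(M)$. Let $\bar f$ be the linear form on $K_\RR$ that agrees with $f$ on simples. Left exactness gives $f\le\bar f$. So for a simple $S$,
\[
\bar f(S)=\sum r_\gamma f(\Psi_\gamma S)\le\bar f(R[S]).
\]
Thus $\bar fR-\bar f$ is nonnegative on simples. It vanishes on $R[X]$, a strictly positive combination of the simples, so it is zero. Therefore $f(\Psi_\gamma S)=\bar f(\Psi_\gamma S)$, and every summand of $f$ is additive along a composition series of $\Psi_\gamma S$. For the summand $\hom(X,-)$, this says that $\Psi_\gamma S$ equals its socle.
\end{proof}

Assume that $\h$ is $\Fu$-stable. Two vertices $v,v'$ are in the same \emph{orbit} if $S_{v'}$ is a summand of some $\Psi_\gamma S_v$. By Lemma~\ref{lem:sat} and adjunction, the matrix of $R$ is symmetric, with one strictly positive block for each orbit. As $R$ is idempotent, each block is the projection onto a unit vector $e_i=\sum_{v\in i}d_v\alpha_v$ with $d_v>0$. The operator $R$ is also self-adjoint for the Euler form.

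\begin{definition}\label{def:fold}
The action is a \emph{weighted folding} if $\h$ is $\Fu$-stable and no edge joins two vertices of one orbit. The Coxeter graph $\Delta$ has the orbits as its vertex set $\Delta_0$. For $i\ne j$ put $b_{ij}=-(e_i,e_j)$. Define $m_{ij}$ by $b_{ij}=2\cos(\pi/m_{ij})$ if $b_{ij}<2$, and put $m_{ij}=\infty$ otherwise.
\end{definition}

The vector $e_i+e_j$ is a positive eigenvector of the subgraph on $i\cup j$, with eigenvalue $b_{ij}$. So if $b_{ij}<2$, all components of this subgraph are ADE with Coxeter number $m_{ij}$. Hence the functors $\Phi_i=\prod_{v\in i}\Phi_v$ define an action of the Artin group $\Br_\Delta$ \cite{Cr}. On $K^\Fu=\bigoplus\RR e_i$, the functor $\Phi_i$ acts as the reflection in $e_i$.

The foldings of \cite{QZ} and \cite{HL} are of this form, so every Coxeter graph occurs. \emph{From now on we fix a weighted folding with $\Delta$ connected.} Then each component of $\Omega$ meets each orbit.

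We have $\Psi_\gamma gE\cong g\Psi_\gamma E$ for $g\in\Br_\Delta$. Indeed, $\Phi_iE$ is the cone of the evaluation map $\bigoplus_{v\in i}\Hom^*(S_v,E)\otimes S_v\to E$. By adjunction, $\Psi_\gamma$ takes this universal map to the one for $\Psi_\gamma E$. In particular $\Br_\Delta$ preserves saturated objects. The layers of a saturated object are also saturated.

\subsection{Tilting in finite type}\

For $T\subset\Delta_0$, let $\Br_T$ be the standard parabolic subgroup, and let $K_T=\bigoplus_{i\in T}\RR e_i$. Let $\h_T\subset\D_T$ be the subcategories generated by the simples over $T$. Call $T$ \emph{spherical} if the form on $K_T$ is positive definite. Comparing Perron eigenvalues shows that this holds exactly when the subgraph over $T$ is a union of ADE graphs. By \cite[\S3]{BT} and \cite{Cr} (cf.\ \cite[\S5.2]{QZ}),
\begin{equation}\label{eq:finite}
T\text{ spherical},\ t\in\Br_T,\ t\h=\h\quad\Longrightarrow\quad t=1.
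\end{equation}
In this subsection $T$ is spherical.

\begin{lemma}\label{lem:tilt}\
\begin{enumerate}
\item For each $\Fu$-stable torsion class $\hT\subset\h_T$ there is $t\in\Br_T$ such that $t^{-1}\h$ is the backward tilt $\langle\hT^\perp,\hT[-1]\rangle$. Dually, each $\Fu$-stable torsion-free class $\hF\subset\h_T$ gives $t\in\Br_T$ with $t^{-1}\h=\langle\hF[1],{}^\perp\hF\rangle$.
\item For each $\nu\in K_T$ one can choose $\hF$ so that $(t^{-1}e_i,\nu)\le0$ for all $i\in T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\h'$ be the backward tilt. Suppose that $g\h$, with $g\in\Br_T$, lies between $\h$ and $\h'$; we start with $g=1$. Then $\h'$ is the tilt of $g\h$ at the $\Fu$-stable torsion class $g\h\cap\h'[1]\subset\hT$. If this class is nonzero, it contains a simple of $g\h$, and hence its whole orbit $i\in T$. Replace $g$ by $g\Phi_i$ and repeat.

If a simple $S$ is used at some step, then $S[-1]$ lies in all later hearts. So the classes of the simples used are distinct roots of a finite root system, and the process stops.

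(2) Tilt forward at an orbit over $T$ whose simples pair positively with $\nu$, as long as there is one. Inductively, the current heart is the forward tilt of $\h$ at the extension closure $\hF$ of the simples used so far. A simple that pairs positively with $\nu$ is not in $\hF[1]$. So it lies in $\h$, and the induction continues. The process stops as in (1).
\end{proof}

We call these elements $t$ \emph{lowering} and \emph{raising}, respectively. They tilt $\wh$ at the same classes. For $E\in\wD$, the definition of tilting gives the following.
\begin{itemize}
\item Let $t$ be lowering and $E\in\wD^{\le l}$. Then $tE\in\wD^{\le l}$, and $t^{-1}H^l(tE)$ is the quotient of $H^lE$ by its largest subobject in $\hT$.
\item Let $t$ be lowering, $E\in\wD^{\ge l}$ and $\Hom(\hT,H^lE)=0$. Then $tE\in\wD^{\ge l}$, and $t^{-1}H^l(tE)$ is an extension of an object of $\hT[-1]$ by $H^lE$.
\item Let $t$ be raising and $E\in\wD^{\ge l}$. Then $tE\in\wD^{\ge l}$, and $t^{-1}H^l(tE)$ is the smallest subobject of $H^lE$ with quotient in $\hF$.
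\item Let $t$ be raising, $E\in\wD^{\le l}$ and $\Hom(H^lE,\hF)=0$. Then $tE\in\wD^{\le l}$.
\end{itemize}
Also, no element of $\Br_T$ changes the multiplicity, in any layer, of a simple that is not over $T$.

\begin{lemma}\label{lem:clear}
Let $X\in\D^{\ge0}$ be saturated and $Y\in\wD^{\le l}$, with $\Hom(H^lY,H^0X)=0$. There is a lowering $t\in\Br_T$ such that $tX\in\D^{\ge0}$ and $H^l(tY)$ has no nonzero quotient in $\h_T$.
\end{lemma}
\begin{proof}
Use $\hT=\{A\in\h_T\mid\Hom(A,H^0X)=0\}$. It is $\Fu$-stable, and it contains every quotient of $H^lY$ that lies in $\h_T$. So $t^{-1}H^l(tY)$ has no nonzero map to $\hT^\perp\cap\h_T$ or to $\hT[-1]$. These two classes generate $t^{-1}\h_T$.
\end{proof}

\begin{lemma}\label{lem:correct}
Let $\hU\subset\D^{\le b}$ and $\hV\subset\D^{\ge-a}$ be $\Fu$-stable classes with $\Hom^{<0}(\hU,\hV)=0$. Suppose that $H^l\hU\subset\h_T$ for $l>0$ and $H^l\hV\subset\h_T$ for $l<0$. Then some $t\in\Br_T$ satisfies $t\hU\subset\D^{\le0}$ and $t\hV\subset\D^{\ge0}$.
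\end{lemma}
\begin{proof}
We may assume $a,b\ge0$. If $b>0$, then $\Hom(H^b\hU,H^{-a}\hV)=0$. Lowering by $\{A\in\h_T\mid\Hom(A,H^{-a}\hV)=0\}$ decreases $b$ and keeps $a$. Dually, if $a>0$ we can decrease $a$ and keep $b$.
\end{proof}

\section{Fusion-stable hearts}\label{sec:hearts}

\subsection{Harmonic extension}\

For $E\in\D$ put $x_l(E)=R[H^lE]\in K^\Fu$. For $x=\sum x_ie_i$ put $\rho(x)=\sum x_i$. For spherical $T$, let $p_T(x)$ be the unique vector in $x+K_T$ that is orthogonal to $K_T$. The vector $p_T(x_l(gE))$ depends only on the coset $\Br_Tg$. As $E$ and $T$ vary, $\rho(p_T(x_l(E)))$ takes finitely many values below any bound.

The inverse of the Gram matrix of $(e_i)_{i\in T}$ has nonnegative entries. So $p_T(x)\ge0$ if $x\ge0$, and $p_T(x)\ge x$ if $x$ is antidominant. With $p=p_T(x)$ we also have the following.
\begin{itemize}
\item[(H1)] For $i\in T$, the difference $p_{T\setminus i}(x)-p$ is $x_i-p_i$ times a nonzero nonnegative vector.
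\item[(H2)] For spherical $T'\supset T$, there are $\kappa_i>0$ depending on $T'$ with
\[\rho(p)-\rho(p_{T'}(x))=\sum_{i\in T'\setminus T}\kappa_i\,(p,e_i).\]
\item[(H3)] Let $p\ge0$ and let $T'$ be spherical. If $(p,e_j)\ge0$ for all $j\in T'$ and $(p,e_i)>0$, then $T'\cup\{i\}$ is spherical.
\end{itemize}
For (H3), let $C$ be the Gram matrix of the component of $T'\cup\{i\}$ containing $i$. The restriction $q$ of $p$ to this component satisfies $q\ge0$, $Cq\ge0$ and $Cq\ne0$. By Vinberg's trichotomy \cite[Thm.~4.3, Lem.~4.5]{K}, $C$ is positive definite.

\subsection{The bottom layer}\

\begin{lemma}\label{lem:ineq}
Let $X\in\D^{\ge0}$ be saturated and $T$ spherical. Put $N=H^0X$ and $p=p_T(x_0(X))$. Suppose that $x_0(tX)\ge p$ for every raising $t\in\Br_T$. Call the hypothesis \emph{strict} if these inequalities are strict at every $i\in T$.
\begin{enumerate}
\item For each $\nu\in K_T$ there is $N'\subset N$ with $N/N'\in\h_T$ and $(R[N'],\nu)\le0$. In the strict case, $(R[N'],\nu)<0$ if $\nu\ne0$.
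\item Let $M\in\wh$ have no nonzero quotient in $\h_T$, and let $\Hom(M,N)=0$. Then
\[(p,M)+\sum_\gamma r_\gamma\hom^1(M,\Psi_\gamma N)\ge0.\]
In the strict case, equality implies $(K_T,M)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $t$ from Lemma~\ref{lem:tilt}(2) and put $N'=t^{-1}H^0(tX)$. Write $x_0(tX)=p+\sum_{i\in T}\lambda_ie_i$. Then $\lambda_i\ge0$, and $\lambda_i>0$ in the strict case. Since $t$ fixes $p$ and $(p,\nu)=0$, we get $(R[N'],\nu)=\sum\lambda_i(t^{-1}e_i,\nu)$. The claim follows.

(2) Choose $\nu\in K_T$ with $(-,\nu)=(-,M)$ on $K_T$, and take $N'$ from (1). Put $A=\Psi_\gamma(N/N')$. As $\Hom(M,A)=0$, formula \eqref{eq:euler} gives
\[(A,M)\le\hom(A,M)\le\hom(\Psi_\gamma N,M).\]
As $N$ is saturated, $\Hom(M,\Psi_\gamma N)=0$. Applying \eqref{eq:euler} again gives $(\Psi_\gamma N',M)\ge-\hom^1(M,\Psi_\gamma N)$. Sum this with weights $r_\gamma$, and use
\[(R[N'],M)=(p,M)+(R[N'],\nu).\qedhere\]
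\end{proof}

Call $X$ a \emph{semibrick} if $\Hom^{<0}(X,X)=0$ and $\End(X)$ is semisimple. It is a \emph{brick} if moreover $\End(X)=\mathbf{k}$.

\begin{proposition}\label{prop:split}
Let $X\in\D^{[0,b]}$ be a saturated semibrick, where $b=\infty$ is allowed. Let $T$ be spherical, and call $t\in\Br_T$ \emph{admissible} if $tX\in\D^{[0,b]}$. Suppose that $p=p_T(x_0(X))$ is antidominant, and that $x_0(tX)_i>p_i$ for all admissible $t$ and all $i\in T$. Then for some admissible $t$ we have
\[tX=H^0(tX)\oplus\tau_{\ge1}(tX),\]
and the two summands are orthogonal.
\end{proposition}
\begin{proof}
We may replace $X$ by any admissible translate, and we always write $N=H^0X$. By descending induction on $l\ge0$, we arrange that $\tau_{>l}X$ is orthogonal to $N$ and to $\D_T$. The case $l=0$ is the proposition. Suppose that this holds for some $l$ with $1\le l\le b$.

\textbf{Step 1.} By Lemma~\ref{lem:survive}(2), $\Hom(H^lX,N)=0$. Apply Lemma~\ref{lem:clear} to $Y=\tau_{\le l}X$. The resulting lowering element is admissible. It fixes $\tau_{>l}X$ and changes $N$ only by an object of $\D_T$, so the inductive hypothesis persists. We may therefore assume that $M=H^lX$ has no nonzero quotient in $\h_T$. If $b$ is finite, the same is true of $H^bX$. Thus every raising element is admissible, and the strict hypothesis of Lemma~\ref{lem:ineq} holds.

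\textbf{Step 2.} We still have $\Hom(M,N)=0$, and we claim that $\Hom^1(M,N)=0$. For $l\ge2$ this is Lemma~\ref{lem:survive}(1). For $l=1$, the proof of that lemma turns a nonzero class into a nonzero map $\varphi\colon X\to N\to X$ whose restriction to $N$ is zero. Every $\psi\in\End(X)$ preserves $N$, so $(\psi\varphi)^2=0$. This contradicts semisimplicity.

\textbf{Step 3.} As $p$ is antidominant, $(p,M)\le0$. Lemma~\ref{lem:ineq}(2) now gives $(p,M)=0$ and $(K_T,M)=0$. Hence
\[0=(R[N],M)=\sum r_\gamma\hom(\Psi_\gamma N,M).\]
So $M$ is orthogonal to $N$.

\textbf{Step 4.} Let $A\in\h_T$ be a quotient of an object of $\add N$. Each $\Psi_\gamma A$ is again such a quotient, so it has no nonzero map to or from $M$. Since $(R[A],M)=0$, formula \eqref{eq:euler} shows that $A$ is orthogonal to $M$. A composition factor of $A$ is the kernel of a surjection between two such quotients, so it is also orthogonal to $M$.

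Every simple over $T$ occurs in this way. Indeed, for $i\in T$ apply Lemma~\ref{lem:ineq}(1) to the vector $\nu\in K_T$ dual to $e_i$. It gives $(R[N'])_i\le p_i<(R[N])_i$, so $N/N'$ has a composition factor in the orbit $i$. The objects $\Psi_\gamma(N/N')$ supply the rest of the orbit. Thus $M$ is orthogonal to $\D_T$, which completes the induction.
\end{proof}

\subsection{Classification}\

\begin{theorem}\label{thm:descent}
Let $X$ be a saturated semibrick that is not a sum of two nonzero orthogonal saturated objects. Then $gX[k]\in\h$ for some $g\in\Br_\Delta$ and $k\in\ZZ$.
\end{theorem}
\begin{proof}
Let $b$ be minimal such that some $gX[k]$ lies in $\D^{[0,b]}$, and suppose $b\ge1$. Among all such translates $X'$ and all spherical $T$, minimize first $\rho(p_T(x_0(X')))$ and then $|T|$. Rename $X'$ as $X$, and put $p=p_T(x_0(X))$.

If $(p,e_i)>0$ for some $i$, then $T\cup\{i\}$ is spherical by (H3) and gives a smaller value by (H2). So $p$ is antidominant. If $x_0(tX)_i\le p_i$ for an admissible $t$ and some $i\in T$, then $(tX,T\setminus i)$ is a better choice by (H1).

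Hence Proposition~\ref{prop:split} applies. Its two summands are saturated, so one of them is zero. This contradicts the minimality of $b$.
\end{proof}

\begin{corollary}\label{cor:class}\
\begin{enumerate}
\item Every $\Fu$-stable finite heart equals $g\h[k]$ for some $g\in\Br_\Delta$ and $k\in\ZZ$.
\item For each brick $X\in\D$ there are $g\in\Br_\Omega$ and $k\in\ZZ$ such that $gX[k]$ lies in $\h$ and either is simple or has antidominant class.
\item Every spherical object is isomorphic to $gS_v$ for some $g\in\Br_\Omega$ and some $v$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The sum $X$ of the simples of the heart is a saturated semibrick by Lemma~\ref{lem:sat}, and it generates $\D$. An orthogonal decomposition of $X$ into saturated objects would split $\Omega$ into two unions of orbits with no edge between them. This is impossible as $\Delta$ is connected. So Theorem~\ref{thm:descent} gives an inclusion of hearts, which must be an equality.

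(2) A brick is supported on one component of $\Omega$. Applying Theorem~\ref{thm:descent} to that component with the trivial action, we may assume $X\in\h$. Suppose that $X$ is not simple and $(X,S_v)>0$. By \eqref{eq:euler} and the brick property, exactly one of $\Hom(S_v,X)$ and $\Hom(X,S_v)$ is nonzero. So one of $\Phi_v^{\pm1}X$ lies in $\h$, and it has smaller length. Now use induction.

(3) A spherical object has $(X,X)=2$, so the antidominant case does not occur. The shift is absorbed by $\Phi_vS_v=S_v[-1]$.
\end{proof}

\section{Faithfulness of the braid action}\label{sec:faith}

Suppose in this section that $\Delta_0$ is not spherical. Then no component of $\Omega$ is Dynkin, so there is a sincere antidominant $n\in K$. Put $X_n=\bigoplus S_v^{\oplus n_v}$. This is a saturated semibrick.

\begin{lemma}\label{lem:sincere}
For every $g\in\Br_\Delta$, the class of $H^0(gX_n)$ is sincere. In particular $g\h\ne\h[k]$ for $k\ne0$.
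\end{lemma}
\begin{proof}
The object $M=H^0(g^{-1}O_v)$ has class $[O_v]+\mu$, with $\mu\in K$ and $\mu\ge0$. So $(M,n)\le-n_v<0$, and $\Hom^1(M,X_n)\ne0$. Lemma~\ref{lem:survive}(1) gives $\Hom^1(O_v,gX_n)\ne0$. Now use \eqref{eq:frame}.
\end{proof}

For spherical $J$, call a saturated $X\in\D^{\ge0}$ \emph{$J$-minimal} if $x_0(tX)\ge p_J(x_0(X))$ for all $t\in\Br_J$ with $tX\in\D^{\ge0}$.

\begin{lemma}\label{lem:two}
Let $T$ be spherical, $J,J'\subset T$ and $h\in\Br_T$. Suppose that $X$ is $J$-minimal and $hX$ is $J'$-minimal. Put $p=p_J(x_0(X))$ and $p'=p_{J'}(x_0(hX))$. Suppose that $(p,e_i)<0$ for $i\in T\setminus J$ and $(p',e_i)<0$ for $i\in T\setminus J'$. Then $J=J'$ and $h\in\Br_J$.
\end{lemma}
\begin{proof}
For each vertex $v$ over $T\setminus J'$ put $Y_v=h^{-1}O_v$, and let $Y=\bigoplus Y_v$. Write $p_v$ and $p'_v$ for the coefficients of $\alpha_v$ in $p$ and $p'$. By \eqref{eq:frame},
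\[\Hom^{\le0}(Y,X)=0,\qquad\sum_\gamma r_\gamma\hom^1(Y_v,\Psi_\gamma X)=p'_v.\]
We may replace $(X,Y,h)$ by $(tX,tY,ht^{-1})$ whenever $t\in\Br_J$ and $tX\in\D^{\ge0}$.

Suppose that $Y\in\wD^{\le l}$ with $l\ge0$. Then $\Hom(H^lY,H^0X)=0$. By Lemma~\ref{lem:clear} we may assume that $M=H^lY$ has no nonzero quotient in $\h_J$. If $l>0$, then $M\in\h_T$, and $\Hom^1(M,H^0X)=0$ by Lemma~\ref{lem:survive}(1). Lemma~\ref{lem:ineq}(2) gives $(p,M)\ge0$. Hence $M\in\h_J$, and so $M=0$.

We may therefore take $l=0$. Write $[H^0Y_v]=[O_v]+\mu_v$, where $\mu_v\ge0$ is supported over $T$. Lemmas~\ref{lem:survive}(1) and~\ref{lem:ineq}(2) give
\begin{equation}\label{eq:two}
p'_v-p_v\ge-(p,\mu_v)\ge0.
\end{equation}
So $q=p'-p\in K_T$ is nonnegative on $T\setminus J'$. By symmetry it is nonpositive on $T\setminus J$. It follows that $(q,q)=(p',q)-(p,q)\le0$. Hence $p=p'$, and so $J=J'$.

Now \eqref{eq:two} shows that $\mu_v$ is supported over $J$. Since $O_v$ is orthogonal to $\D_J$ and $H^0Y_v$ has no nonzero quotient in $\h_J$, we get $H^0Y_v=O_v$. By \eqref{eq:frame}, $\Hom^1(O_v,\tau_{<0}Y_v)=0$. As $Y_v$ is indecomposable, $Y_v\cong O_v$.

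By \eqref{eq:frame} again, $h$ preserves the layer multiplicities of all simples not over $J$. Apply Lemma~\ref{lem:correct} to $\hU=\hV=h\h$. It gives $t\in\Br_J$ with $th\h=\h$, and $th=1$ by \eqref{eq:finite}.
\end{proof}

Let $\hC$ be the poset of cosets $\Br_Tg$ with $T$ spherical, ordered by inclusion. It is connected, because $\Br_{\{i\}}g$ contains both $g$ and $\Phi_ig$.

\begin{theorem}\label{thm:faith}
If $g\in\Br_\Delta$ and $g\h=\h$, then $g=1$. Moreover $\hC$ is contractible.
\end{theorem}
\begin{proof}
For $c=\Br_Tg$, let $a(c)$ be the least $l$ such that $x_l(gX_n)$ has a nonzero coordinate outside $T$. By Lemma~\ref{lem:sincere}, $a(c)\le0$. Put $p(c)=p_T(x_{a(c)}(gX_n))$. After repeated raising by $\h_T$, we may choose the representative $g$ with $gX_n\in\D^{\ge a(c)}$.

Well-order $\hC$ lexicographically by $(-a(c),\rho(p(c)),-|T|)$, breaking ties arbitrarily, and add the vertices in this order. The link along which $c$ is attached is a join $L(c)*U(c)$. Here $L(c)$ consists of the earlier cosets contained in $c$, and $U(c)$ of the earlier cosets containing $c$. Attaching a vertex along a contractible link does not change the homotopy type. Attaching it along an empty link creates a component.

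\textbf{Upper links.} Put $p=p(c)$. The cosets strictly containing $c$ correspond to the simplices $T'\setminus T$ of a simplicial complex $\Sigma$, where $T'\supsetneq T$ is spherical. Such a coset is earlier exactly when $\rho(p_{T'}(p))\le\rho(p)$.

Let $\ell$ be the function on $\Sigma$ that is affine on simplices and has value $(p,e_i)$ at $i$. Subdivide $\Sigma$ barycentrically, using the weights $\kappa_i$ of (H2) to place the barycentres. Then $U(c)$ is the full subcomplex on the new vertices with $\ell\ge0$. In either triangulation, the set $\{\ell\ge0\}$ retracts linearly onto the full subcomplex on its vertices. So $U(c)$ is homotopy equivalent to the full subcomplex of $\Sigma$ on $\{i\mid(p,e_i)\ge0\}$. This has two consequences.
\begin{itemize}
\item If $(p,e_i)>0$ for some $i$, this subcomplex is a cone by (H3). So $U(c)$ is contractible.
\item Suppose we only allow $T'$ inside a fixed spherical set. Then the subcomplex is a simplex or is empty. It is empty exactly when $(p,e_i)<0$ for all allowed $i\notin T$.
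\end{itemize}

\textbf{Lower links.} The set $L(c)$ consists of the subcosets $c'$ with $a(c')=a(c)$ and $\rho(p(c'))<\rho(p(c))$. If it is empty, then (H1) shows that $gX_n[a(c)]$ is $T$-minimal.

We claim that $L(c)$ is empty or contractible, and argue by induction on $|T|$. Build $L(c)$ in the given order. An element $c'$ of type $J$ is attached along the join of $L(c')$ with the part of $U(c')$ whose types lie in $T$. Each factor is empty or contractible. If both are empty, then $c'$ has a $J$-minimal representative, and $(p(c'),e_i)<0$ for all $i\in T\setminus J$. By Lemma~\ref{lem:two} there is at most one such $c'$. This proves the claim.

\textbf{Terminal cosets.} Call $c$ \emph{terminal} if $L(c)$ is empty and $p(c)$ is antidominant. Every other coset is attached along a contractible link, and has a neighbour with strictly smaller $(-a,\rho(p))$.

Let $c$ be terminal, with $a=a(c)$ and $p=p(c)$. Suppose that some $g\in c$ has $gX_n\in\D^{\ge a}$ and $x_a(gX_n)_i=p_i$ for some $i\in T$. Then pass to $\Br_{T\setminus i}g$. This keeps $p$ and the minimality, by (H1). After finitely many steps, the hypothesis of Proposition~\ref{prop:split} holds with $b=\infty$.

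As in Corollary~\ref{cor:class}(1), $X_n$ has no orthogonal saturated decomposition. So $c$ contains an element $g$ with $g\h=\h[-a]$, and $a=0$ by Lemma~\ref{lem:sincere}. The image of $g$ in $W_\Omega$ preserves the positive roots, so it is trivial. Hence $x_0(gX_n)=Rn$, which is antidominant. This gives $p\ge Rn$, while minimality gives $p\le Rn$.

All terminal cosets therefore have $(a,p)=(0,Rn)$. It follows that they form an initial segment $\hC_0$, and that $\hC_0\subset\hC$ is a homotopy equivalence.

Let $B_0$ be the stabilizer of $\h$. By \eqref{eq:finite}, each terminal coset contains exactly one element of $B_0$. Each singleton $\{g\}$ with $g\in B_0$ is terminal. So $\hC_0$ is a disjoint union of cones indexed by $B_0$. Since $\hC$ is connected, $B_0=\{1\}$ and $\hC$ is contractible.
\end{proof}

By \cite{CD}, the contractibility of $\hC$ is the $K(\pi,1)$-conjecture for $\Delta$, first proved in \cite{O1}.

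\section{Gaps in stability conditions}\label{sec:gap}

In this section $\Omega$ is connected and the action is trivial. Let $\sigma=(Z,\hP)$ be a stability condition. The support property says that $\|[E]\|\le C|Z(E)|$ for some constant $C$ and all semistable $E$. By \cite{B1}, small perturbations of $Z$ lift to deformations of $\sigma$, and the phases $\phi^\pm(E)$ vary continuously.

Consider the closed convex cone
\[\hI=\{x\in K_\RR\mid wx\ge0\text{ for all }w\in W_\Omega\}.\]
It contains all nonnegative antidominant vectors. Stable objects are bricks. By Corollary~\ref{cor:class}(2), their classes are real roots or lie in $\pm\hI$. In particular, \emph{each such class is nonnegative or nonpositive, and so are all its $W_\Omega$-translates.}

Call $\Omega$ \emph{indefinite} if it is neither Dynkin nor affine. Then there is a sincere $u\in K$ with $(u,\alpha_v)<0$ for all $v$ \cite[Thm.~4.3]{K}, and $\hI$ has nonempty interior. Call $Z$ \emph{generic} if it takes any two independent vectors of $K$ to $\RR$-independent numbers. Generic central charges are dense.

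\begin{lemma}\label{lem:imag}
Let $\Omega$ be indefinite and $Z$ generic. After applying a braid and a shift to $\sigma$, there is a stable object $Y\in\h$ with sincere antidominant class.
\end{lemma}
\begin{proof}
Take $u$ as above. Among finite families of stable objects $Y_j$ with $\sum[Y_j]=u$, choose one that minimizes $\sum|Z(Y_j)|$. This is possible by the support property. Put $\beta_j=[Y_j]$. We claim that
\begin{equation}\label{eq:pos}
(\beta_i,\beta_j)\ge0\quad\text{unless}\quad\beta_i\in\RR_{>0}\beta_j.
\end{equation}
Suppose not. Then the two phases differ modulo $2$. After an even shift, $\Hom^1(Y_i,Y_j)$ and its dual $\Hom^1(Y_j,Y_i)$ are nonzero. So we may assume $\phi_j<\phi_i\le\phi_j+1$. If $\phi_i=\phi_j+1$, then $Y_i\cong Y_j[1]$ and both can be discarded.

Otherwise take a nonsplit triangle $Y_j\to E\to Y_i$. The stable factors of $E$ have phases in $[\phi_j,\phi_i]$. By the triangle inequality, their total mass is at most $|Z(Y_i)|+|Z(Y_j)|$, with equality only if they all have phase $\phi_i$ or $\phi_j$. In that case the top Harder-Narasimhan factor of $E$ has central charge $Z(Y_i)$ and maps nontrivially to $Y_i$. This map is then an isomorphism, and the triangle splits. So the mass has strictly decreased, which proves \eqref{eq:pos}.

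If $\beta_j$ is a real root, then \eqref{eq:pos} gives $(u,\beta_j)\ge2$, so $\beta_j\le0$. Since $u$ is sincere, some $\beta_j$ lies in $\hI$; say $j=1$. By Corollary~\ref{cor:class}(2), a braid and an even shift move $Y_1$ into $\h$ with $\beta_1$ antidominant. This replaces $u$ by some $wu\ge u$, which is still sincere.

Suppose that $\beta_1$ is not sincere. Choose $v$ outside its support and adjacent to it, so that $(\beta_1,\alpha_v)<0$. By \eqref{eq:pos}, every nonnegative $\beta_j$ has zero coordinate at $v$. All other $\beta_j$ are nonpositive. This contradicts the sincerity of $\sum\beta_j$.
\end{proof}

\begin{lemma}\label{lem:window}
Let $\Omega$ be indefinite and $Z$ generic. Then $g\h\subset\hP(\theta-1,\theta+1)$ for some $g\in\Br_\Omega$ and $\theta\in\RR$.
\end{lemma}
\begin{proof}
Take $Y$ from Lemma~\ref{lem:imag}, and let $\theta$ be its phase. Put $T=\{v\mid(Y,S_v)=0\}$. This is a proper subset, because $\Omega$ is not affine. It is spherical by Vinberg's trichotomy, because $[Y]$ is sincere.

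Let $E\not\cong Y$ be stable, and suppose $H^lE\notin\h_T$. Then $(H^lE,Y)<0$, so $\Hom^1(H^lE,Y)\ne0$. By Lemma~\ref{lem:survive}(1), $\Hom^{1-l}(E,Y)\ne0$. If $\phi(E)\ge\theta$, this forces $l\le0$. If $\phi(E)\le\theta$, then duality forces $l\ge0$.

The phases of objects of $\h$ are bounded, since $\h$ is finite. So Lemma~\ref{lem:correct} applies to $\hU=\hP({\ge}\theta)$ and $\hV=\hP({\le}\theta)$. It gives $t$ with $t\hU\subset\D^{\le0}$ and $t\hV\subset\D^{\ge0}$. Then $\Hom(\hU[1],t^{-1}\h)=0$ and $\Hom(t^{-1}\h,\hV[-1])=0$, which is the claim.
\end{proof}

\begin{lemma}\label{lem:nonzero}
Let $\Omega$ be indefinite, and suppose that $g\h\subset\hP(\theta-1,\theta+1)$ for some $g$ and $\theta$. Then $Z$ does not vanish at any interior point of $\hI$.
\end{lemma}
\begin{proof}
The hypothesis is open in $(\sigma,\theta)$. After a perturbation, it is enough to show that $Z(u)\ne0$ for an integral interior point $u$. As only countably many phases occur, we may assume $\hP(\theta)=0$. Rotate so that $\theta=0$.

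Each simple of $g\h$ lies in $\hP(0,1)$ or in $\hP(-1,0)$. Tilting at it, backward or forward respectively, gives another heart inside $\hP(-1,1)$. So we may prescribe the image of $g$ in $W_\Omega$. A translate of $u$ with least coordinate sum is antidominant and sincere. Hence we may assume that $g=1$ and that $u$ is antidominant and sincere.

The classes $\hT=\h\cap\hP(0,1)$ and $\hF=\h\cap\hP(-1,0)$ form a torsion pair in $\h$. The function $y=\im Z$ is positive on nonzero objects of $\hT$ and negative on nonzero objects of $\hF$. Among objects of $\h$ of class $u$, choose one whose torsion part $A$ minimizes $y(A)$. Let $B$ be its torsion-free part. If $A=0$ or $B=0$, then $y(u)\ne0$ and we are done.

Otherwise $[A]$ and $[B]$ are not proportional. Write $[A]=\sum s_vu_v\alpha_v$ with $0\le s_v\le1$ not all equal. Then
\[
(A,B)=\sum_v(u,\alpha_v)\,u_vs_v(1-s_v)-\sum_{\text{edges }vv'}u_vu_{v'}(s_v-s_{v'})^2<0.
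\]
So there is a nonsplit sequence $0\to B\to M\to A\to0$. Let $A'$ be the torsion part of $M$. The map $A'\to A$ has kernel in $\hF$ and cokernel in $\hT$, and it is not an isomorphism. Hence $y(A')<y(A)$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:gap}
For every $\sigma\in\Stab(\D_2(\Omega))$ there are $\theta\in\RR$ and $\epsilon>0$ with $\hP(\theta-\epsilon,\theta+\epsilon)=0$. For any such $\theta$, the heart $\hP(\theta,\theta+1]$ is finite.
\end{theorem}
\begin{proof}
If $\Omega$ is Dynkin, there are finitely many stable classes. If $\Omega$ is affine, they have the form $\alpha+k\delta$ with $\alpha$ in a finite set. Then the phases are discrete, except possibly near those of $\pm Z(\delta)$. If $Z$ has real rank one, the phases lie in a coset of $\ZZ$. So assume that $\Omega$ is indefinite and $Z$ has real rank two.

Suppose that $Z$ vanishes at a nonzero point of $\hI$. After a perturbation, it vanishes at an interior point. For maps of rank two this is an open condition, so we may also take $Z$ generic. This contradicts Lemmas~\ref{lem:window} and~\ref{lem:nonzero}.

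Hence $Z(\hI)$ is a closed convex cone containing no line. Choose a closed sector $\Lambda\subset\CC$ of positive angle that meets $\pm Z(\hI)$ only at $0$. Each $w\in W_\Omega$ changes the sign of only finitely many real roots. So the directions of the real roots accumulate only in $\pm\hI$, and $Z^{-1}(\Lambda)$ contains finitely many stable classes. This gives $\theta$ and $\epsilon$.

By the support property, $\im(e^{-\sqrt{-1}\pi\theta}Z)$ has a positive lower bound on the nonzero objects of $\hP(\theta,\theta+1]$. So this heart has finite length. Its simples form a basis of $K$, so there are finitely many.
\end{proof}

\section{Applications}

\subsection{Hyperplane arrangements of arbitrary Coxeter type}\

\textbf{Fusion-stable stability conditions.}
A stability condition is \emph{$\Fu$-stable} if each $\hP(\phi)$ is $\Fu$-stable and $Z\Psi_\gamma=\FP(\gamma)Z$ for all $\gamma$. The second condition says that $Z=ZR$, so these central charges form the space $\mathfrak{h}_\Delta=\Hom_\RR(K^\Fu,\CC)$. Let $\hZ$ be the central charge map. By \cite[Thm.~4.9]{QZ} and \cite[Thm.~A]{DHL}, $\Stab(\D)^\Fu$ is open and closed in $\hZ^{-1}(\mathfrak{h}_\Delta)$.

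Let $U$ be the set of stability conditions with heart $\h$, with $Z\in\mathfrak{h}_\Delta$ and with $\im Z(e_i)>0$ for all $i$. It is connected and contains a point at which all simples have the same phase. So $U\subset\Stab(\D)^\Fu$.

\textbf{Hyperplane complements.}
Let $I_\Delta$ be the interior of the Tits cone of the Coxeter group $W_\Delta$ in the real dual of $K^\Fu$. Put
\[
\hreg=\{Z\in\mathfrak{h}_\Delta\mid\im Z\in I_\Delta,\ Z(we_i)\ne0\text{ for all }w,i\},\qquad\Upsilon_\Delta=\CC^*\cdot\hreg.
\]
Equivalently, $Z\in\Upsilon_\Delta$ if for some $w\in W_\Delta$ the numbers $Z(we_i)$ lie in an open half-plane bounded by a line through $0$. In finite type, $\Upsilon_\Delta=\hreg$ is the space in \cite{QZ}. For the foldings of \cite{HL}, $\Upsilon_\Delta$ is their $\Upsilon_{\mathrm{reg}}$.

The group $W_\Delta$ acts freely and properly on $\hreg$, and $\pi_1(\hreg/W_\Delta)=\Br_\Delta$ \cite{L}. The $i$-th generator is a path from $Z\in\hZ(U)$ to its $i$-th reflection, along which only $Z(e_i)$ crosses the real axis. The quotient $\hreg/W_\Delta$ is aspherical by \cite[Thm.~1.1]{O1}. In infinite type this also follows from Theorem~\ref{thm:faith} and \cite{CD}.

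\textbf{Main application.}

\begin{theorem}\label{thm:main}
For every weighted folding onto a connected Coxeter graph $\Delta$, the following hold.
\begin{enumerate}
\item $\Stab(\D)^\Fu=\CC\cdot\Br_\Delta\cdot\,U$, and $\Br_\Delta$ acts freely on this space.
\item $\Stab(\D)^\Fu$ is contractible, and $\hZ\colon\Stab(\D)^\Fu\to\Upsilon_\Delta$ is the universal covering.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\sigma$ be $\Fu$-stable. Its restriction to one component $\Omega'$ of $\Omega$ has a gap of phases, by Theorem~\ref{thm:gap}. Since $\Omega'$ meets every orbit, each nonzero semistable $E$ has some $\Psi_\gamma E$ with a nonzero summand supported on $\Omega'$. This summand has the same phase as $E$. So $\sigma$ has the same gap.

A rotation of $\sigma$ therefore has a $\Fu$-stable finite heart, with $\im Z>0$ on its simples. By Corollary~\ref{cor:class}(1), this heart is $g\h[k]$. This proves the equality. Freeness follows from Theorem~\ref{thm:faith} and \eqref{eq:finite}.

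(2) By (1), the image of $\hZ$ is $\Upsilon_\Delta$. Near a point of $\Upsilon_\Delta$, there are $w$ and $C$ such that $\|x\|\le C|Z(x)|$ for all $x$ in the cones $\pm w(\RR_{\ge0}^{\Omega_0})$. By Corollary~\ref{cor:class}(2), these cones contain the classes of all bricks. So all stability conditions over this neighbourhood have the same support constant. The deformation theorem \cite[Thm.~7.1]{B1} then shows that $\hZ$ is a covering, as in \cite[Prop.~8.3]{B3}.

Let $\Stab^+$ be the component of $\Stab(\D)^\Fu\cap\hZ^{-1}(\hreg)$ containing $U$, and fix $\sigma_0\in U$. When $Z(e_i)$ crosses the real axis, the heart is tilted at the orbit $i$. So, with a suitable orientation, the $i$-th generator of $\pi_1(\hreg/W_\Delta)$ lifts to a path from $\sigma_0$ to $\Phi_i\sigma_0$. Hence $\Stab^+$ is $\Br_\Delta$-invariant, and its fibre through $\sigma_0$ over $\hreg/W_\Delta$ is the free orbit $\Br_\Delta\sigma_0$. Thus $\Stab^+$ is the universal cover of $\hreg/W_\Delta$, and it is contractible.

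By (1), every $\sigma$ is a rotation of a point of $\Stab^+$. In finite type $\Stab^+$ is invariant under rotation, so the proof is complete.

In infinite type, let $J_\sigma\subset\RR$ be the nonempty set of $\theta$ such that the rotation of $\sigma$ by $\theta$ lies in $\Stab^+$. The cone $I_\Delta$ is convex and does not contain $0$. So the set of $\theta$ for which the rotated central charge lies in $\hreg$ consists of the $2\ZZ$-translates of one open interval. The set $J_\sigma$ is a union of such intervals.

If $J_\sigma$ contained two of them, then $\Stab^+[2k]=\Stab^+$ for some $k\ne0$. We would get $\sigma_0[2k]=g\sigma_0$ for some $g$, contrary to Lemma~\ref{lem:sincere}. So $J_\sigma$ is an interval.

The open set $\{(\sigma,\theta)\mid\theta\in J_\sigma\}$ is homeomorphic to $\Stab^+\times\RR$, so it is contractible. Its projection to $\Stab(\D)^\Fu$ has nonempty convex fibres, so a partition of unity gives a section. Hence $\Stab(\D)^\Fu$ is a retract of a contractible space.
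\end{proof}

\subsection{Kleinian singularities}\

Let $\Omega$ be an affine ADE graph. Then $\D_2(\Omega)$ is the derived category of coherent sheaves on the minimal resolution of the corresponding Kleinian singularity, with support on the exceptional fibre \cite{B2}. Bridgeland left open whether exotic autoequivalences could permute components of its stability space. Taking the trivial action answers this in all types.

\begin{corollary}
For every connected graph $\Omega$ without loops, and in particular for every Kleinian singularity, $\Stab(\D_2(\Omega))$ is connected and contractible. Every exact autoequivalence of $\D_2(\Omega)$ is a composite of a shift, a braid, and an autoequivalence that permutes the simples $S_v$.
\end{corollary}
\begin{proof}
The first statement is Theorem~\ref{thm:main}. For the second, apply Corollary~\ref{cor:class}(1) to the image of $\h$.
\end{proof}

\end{document}
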